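\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{subsection}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fY{\mathfrak{Y}}
\newcommand\fU{\mathfrak{U}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\tO{\widetilde{\Omega}}
\DeclareMathOperator\Griff{Griff}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\AJ{AJ}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
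\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GHC{GHC}
\DeclareMathOperator\Spec{Spec}

\begin{document}

\title{Coniveau filtrations with finite coefficients; Hodge--Tate weights
and finiteness of torsion in second Griffiths groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Griffiths group of codimension two cycles of any complex
abelian threefold has finite torsion. The same holds for CM abelian varieties
of any dimension, for Fermat hypersurfaces, and for rigid Calabi--Yau
threefolds over $\Q$. For these varieties this settles the codimension two case
of a problem of Schoen. For an arbitrary smooth projective variety we deduce
finiteness from the generalized Hodge conjecture and the integral Mumford--Tate
conjecture.

These results come from a comparison of coniveau filtrations. Under a
hypothesis on the Galois action, we show that a cohomology class of coniveau
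$\ge c$ modulo $n$ lifts to a Hodge substructure of coniveau $\ge c$ after
multiplication by an integer independent of $n$. In particular, for a CM abelian
variety the generalized Hodge conjecture holds with $\Z/n$-coefficients for all
$n$ prime to a fixed integer.
\end{abstract}

\tableofcontents

\section*{Introduction}

For a smooth projective complex variety $X$, let $\Griff^r(X)$ be the group of
homologically trivial cycles of codimension $r$ modulo algebraic equivalence.
The problem whether its torsion subgroup is finite goes back to Schoen
\cite{Sch92}. Schreieder \cite{Schr} showed that it can be infinite for $r=3$.
For $r=2$ the theorem of Merkurjev and Suslin \cite{MS} implies that the
$n$-torsion is finite for each $n$. This leaves two ways for finiteness to fail:
$\Griff^2(X)$ could contain $\Q_p/\Z_p$ for some $p$, or it could have
$p$-torsion for infinitely many $p$.

Our aim is to exclude both. We prove (Theorem \ref{tuncond}) that
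$\Griff^2(X)_{tors}$ is finite if $X$ is one of the following, or is rationally
dominated by one of them:
\begin{itemize}
\item any abelian threefold;
\item an abelian variety of odd dimension with endomorphism ring $\Z$;
\item a CM abelian variety, or a product of curves with CM Jacobians;
\item a rigid Calabi--Yau threefold defined over $\Q$.
\end{itemize}
The first case uses Markman's proof of the Hodge conjecture for abelian
fourfolds \cite{Mar}. The third uses the generalized Hodge conjecture for CM
abelian varieties, proved in the recent preprint \cite{OAI}; nothing else
depends on that preprint.

We do not settle the problem for all varieties unconditionally. For a general
$X$ we prove that finiteness follows from the generalized Hodge conjecture
together with the integral Mumford--Tate conjecture (Theorem \ref{tcond}(2)).

Torsion in $\Griff^2(X)$ comes from classes in $H^3(X,\Z)$ that vanish on a
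Zariski open set modulo $n$, although they do not vanish there rationally.
Accordingly, our main result (Theorem \ref{tmain}) compares coniveau modulo $n$
with Hodge coniveau, in all degrees and codimensions and uniformly in $n$. For
an abelian variety it only requires the usual Mumford--Tate conjecture.

The idea of bounding coniveau modulo $p$ by $p$-adic Hodge theory, and of
strengthening the bound by irreducibility of the Galois action, is due to Bloch
and Esnault \cite{BE}, who worked at primes of good ordinary reduction. Schoen
\cite{Sch02} applied it to the cube of the Fermat cubic, and Totaro \cite{Tot}
to very general abelian threefolds. Farb, Kisin, and Wolfson \cite{FKW} removed
the ordinarity assumption for large $p$ by means of prismatic cohomology, and
Scavia \cite{Sca} used their result to treat the cube of the Fermat cubic at
almost all primes. Restriction to the generic point is also studied by $p$-adic
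methods in \cite{CD}. To these ideas we add two things. The first is an estimate
modulo $p^k$ that holds for every step of the coniveau filtration and at every
prime, including the primes of bad reduction. The second is a direct summand
argument that uses all the places above $p$ and applies to reducible Galois
representations, such as those of CM type. As far as we know, Theorem
\ref{tuncond} was not known for any of the four classes as a whole.

The paper is arranged as follows.

In \S\ref{sprel} we collect facts on coniveau, motivated endomorphisms, and
torsion cycles.

In \S\ref{sht} we show that a class of coniveau $\ge c$ modulo $p^k$ has small
Hodge--Tate components in the highest weights.

In \S\ref{smain} we combine this estimate with the Galois action and prove the
main theorem.

In \S\ref{sappl} we verify its hypotheses for the varieties listed above and
discuss the limits of the method.

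\section{Preliminaries: coniveau, motivated endomorphisms, and torsion cycles}
\label{sprel}

The material of this section is standard. We fix notation in \S\ref{snot},
discuss Galois actions and Hodge--Tate decompositions in \S\ref{srem}, and relate
torsion cycles to coniveau in \S\ref{stors}.

\subsection{Notation and conventions}\label{snot}

Throughout, $X$ is a smooth connected projective complex variety of dimension
$d\ge1$, and $i,c$ are positive integers. We put $H=H^i(X,\Z)/\text{torsion}$
and $H_\Q=H\otimes\Q$. A class and its image in $H$ are denoted by the same
letter.

For a coefficient ring $B$, the subgroup $N^cH^i(X,B)$ consists of the classes
that vanish outside some closed algebraic subset of codimension $\ge c$. An
integral or $p$-adic class has {\it coniveau $\ge c$ modulo $n$} if its reduction
lies in $N^cH^i(X,\Z/n)$.

A rational Hodge structure $V$ of weight $i$ has {\it Hodge coniveau $\ge c$} if
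$V^{b,i-b}=0$ for $b>i-c$. We write $\GHC(X,i,c)$ for the generalized Hodge
conjecture: every Hodge substructure of $H_\Q$ of Hodge coniveau $\ge c$ lies in
$N^cH^i(X,\Q)$.

We choose a model of $X$ over a finitely generated field $F\subset\C$ and put
$\Gamma=\Gal(\overline F/F)$. This group acts on $H^i(X,\Z_p)$ and on
$H^i(X,\Z/n)$. We also choose a finitely generated subring $R\subset F$ with
fraction field $F$, over which the model extends to a smooth projective scheme
whose Hodge cohomology groups are projective $R$-modules.

We write $\cO$ for the ring of integers of $\C_p$, $\fm$ for its maximal ideal,
and $\varpi=\zeta_p-1$. Thus $\varpi^{p-1}\cO=p\cO$.

\subsection{Galois actions and Hodge--Tate decompositions: reminder}\label{srem}

\begin{defi}\label{diota}
1. A {\it $p$-adic identification} is a field isomorphism $\iota:\C\to\C_p$ such
that $\iota(F)\subset\overline\Q_p$. It is {\it good} if $\iota(R)\subset\cO$.

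2. Given $\iota$, the field $\iota(F)$ lies in a finite extension $K$ of $\Q_p$,
and $\Gal(\overline\Q_p/K)$ maps to $\Gamma$. We obtain a Hodge--Tate
decomposition
$$H\otimes\C_p=\bigoplus_b H^b_\iota,$$
where $H^b_\iota$ is a sum of copies of $\C_p(-b)$. We denote by $\theta_\iota$
the projection onto $\bigoplus_{b>i-c}H^b_\iota$, and put
$\Lambda_\iota=\theta_\iota(H\otimes\cO)$.
\end{defi}

The $\cO$-module $\Lambda_\iota$ is free of finite rank. Every
$\Gamma$-equivariant endomorphism of $H\otimes\Q_p$ commutes with
$\theta_\iota$.

We use motivated correspondences in the sense of Andr\'e \cite{And}. They are
obtained from algebraic correspondences by adjoining the inverses of the hard
Lefschetz isomorphisms.

\begin{pr}\label{pfacts}
1. The filtration $N^\bullet H^i(-,B)$, for $B=\Z/n$ or $\Q$, is preserved by
pull-back along any morphism of smooth varieties. The subgroup $N^cH^i(X,\Z/n)$
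is $\Gamma$-stable.

2. Motivated endomorphisms of $H_\Q$ are morphisms of Hodge structures. Each of
them commutes with $\Gamma$, for all $p$, after a finite extension of $F$. The
subspace $N^cH^i(X,\Q)$ is the kernel of a motivated projector. If $X$ is an
abelian variety, then all Hodge endomorphisms of $H_\Q$ are motivated.

3. For every $\iota$ and $b$ there is an isomorphism
$H^b_\iota\cong H^{b,i-b}(X)\otimes_{\C,\iota}\C_p$ compatible with all motivated
endomorphisms.
\end{pr}
\begin{proof}
1. Functoriality is a consequence of Bloch--Ogus theory \cite{BO}. A general
version is \cite[Proposition 4.3.1(I)]{Bon}. For the second statement, the group
$\operatorname{Aut}(\C/F)$ acts on the scheme $X$, preserves codimension, and
surjects onto $\Gamma$.

2. See \cite[\S2.5, Th\'eor\`emes 0.4 and 0.6.2]{And}. The subspace
$N^cH^i(X,\Q)$ is a sum of images of Gysin maps from smooth projective varieties
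\cite[Corollaire 8.2.8]{Del}. So it has a motivated complement, since Andr\'e's
category is semisimple.

3. The $p$-adic de Rham comparison isomorphism is functorial and respects
products, cycle classes, and Poincar\'e duality \cite{Fal,Tsu}. Hence it respects
motivated correspondences, which can all be defined over $\overline F$. Now pass
to graded pieces.
\end{proof}

\begin{lem}\label{lplaces}
Let $E$ be a number field with ring of integers $O_E$, and let $\sigma:E\to\C$ be
an embedding. For every prime $\fp\mid p$ of $E$ there is a $p$-adic
identification $\iota$ such that $\iota\sigma$ induces $\fp$. For all but finitely
many $\fp$ it can be chosen to be good.
\end{lem}
\begin{proof}
Any embedding of a finitely generated subfield of $\C$ into $\C_p$ extends to an
isomorphism $\C\cong\C_p$. Since $\overline\Q_p$ is algebraically closed and has
infinite transcendence degree, an embedding $\sigma(E)\to\overline\Q_p$ inducing
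$\fp$ extends to $F\cdot\sigma(E)$. This proves the first assertion.

For the second, let $R'$ be the subring of $\C$ generated by $R$ and
$\sigma(O_E)$. After inverting one non-zero element, $R'$ is \'etale over a
polynomial ring $O_E[t_1,\dots,t_s]$. For almost all $\fp$ the scheme $\Spec R'$
has a closed point above $\fp$. Lift its coordinates $t_j$ to algebraically
independent integers of a finite unramified extension of $E_\fp$. Hensel's lemma
then gives a homomorphism $R'\to\cO\cap\overline\Q_p$ inducing $\fp$. It is
injective, because it is injective on $O_E[t_1,\dots,t_s]$ and $R'$ is a domain
algebraic over this ring. Extend it to $\C$.
\end{proof}

\subsection{On torsion cycles}\label{stors}

In this subsection $r\ge2$ and $i=2r-1$. Let $J^r(X)$ be the intermediate
Jacobian; its torsion subgroup is $H_\Q/H$. The Abel--Jacobi images of
algebraically trivial cycles form an abelian subvariety $J^r_{alg}(X)$, whose
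rational homology is $N^{r-1}H^{i}(X,\Q)$. So there is a homomorphism
\begin{equation}\label{eaj}
\AJ_{tr}:\Griff^r(X)_{tors}\to (J^r(X)/J^r_{alg}(X))_{tors}
=H_\Q/(H+N^{r-1}H^{i}(X,\Q)).
\end{equation}

\begin{pr}\label{ptors}
1. Every element of the image of (\ref{eaj}) has the form $\alpha/n$, where
$\alpha\in H^{i}(X,\Z)$ has coniveau $\ge r-1$ modulo $n$.

2. For $r=2$ the map (\ref{eaj}) is injective. In particular, $\Griff^2(X)[n]$ is
finite for each $n$.

3. Let $Y\dashrightarrow X$ be a dominant rational map of smooth projective
varieties. If $\Griff^2(Y)_{tors}$ is finite, then so is $\Griff^2(X)_{tors}$.
\end{pr}
\begin{proof}
1. Algebraically trivial cycles form a divisible subgroup of $\CH^r(X)$. So a
torsion element of $\Griff^r(X)$ is represented by a homologically trivial cycle
$z$ with $nz=\sum_j\operatorname{div}(f_j)$, where $f_j$ is a rational function
on a subvariety $W_j$ of codimension $r-1$.

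Let $\gamma$ be the sum of the chains $f_j^{-1}([0,\infty])$, formed on
resolutions of the $W_j$ and oriented so that $\partial\gamma=nz$. Choose an
integral chain $\delta$ with $\partial\delta=z$, and let $\alpha$ be Poincar\'e
dual to $n\delta-\gamma$. Modulo $n$ this class is supported on $\bigcup W_j$.

For a closed form $\omega$ of degree $2d-2r+1$ lying in the Hodge filtration step
$F^{d-r+1}$, we have
$$\int_\gamma\omega=\pm\frac1{2\pi\sqrt{-1}}\sum_j\int_{W_j}d\log f_j\wedge\omega=0,$$
because $\dim W_j=d-r+1$. Hence $\AJ(z)=\alpha/n$.

2. By the Merkurjev--Suslin theorem, $\AJ$ is injective on homologically trivial
torsion classes in $\CH^2(X)$; see \cite[\S18]{MS} and \cite{Mur}. There are a
product of Jacobians $J$ and a homomorphism $J(\C)\to\CH^2(X)_{alg}$, given by a
correspondence, that induces a surjection $J\to J^2_{alg}(X)$. So every torsion
point of $J^2_{alg}(X)$ is the image of an algebraically trivial torsion cycle.
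Therefore a cycle $z$ as in part 1 with $\AJ(z)\in J^2_{alg}(X)$ is algebraically
trivial.

3. Blowing up smooth centres does not change $\Griff^2$, so we may assume that
the map is a morphism $f$. Let $h$ be an ample class on $Y$. Then
$f_*(h^{\dim Y-d}\cdot f^*z)=az$ for an integer $a>0$ independent of $z$. Thus
the kernel of $f^*$ on $\Griff^2(X)$ is killed by $a$, and it is finite by part 2.
\end{proof}

\section{Hodge--Tate components of classes of positive coniveau}\label{sht}

In \S\ref{sbms} we recall the integral form of the Hodge--Tate filtration. In
\S\ref{sest} we combine it with the vanishing of local cohomology on
Cohen--Macaulay schemes to estimate the projections $\theta_\iota$.

\subsection{The integral Hodge--Tate complex: reminder}\label{sbms}

Let $K$ be a finite extension of $\Q_p$. Let $\cY$ be a projective scheme of
relative dimension $d$ over its ring of integers $O_K$, either smooth or strictly
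semistable. Put $Y=\cY\otimes\C_p$, and let $\fY$ be the $p$-adic completion of
$\cY\otimes\cO$. Let $\nu$ be the projection from the pro-\'etale site of the
adic space of $Y$ to the \'etale site of $\fY$. Set
$$\cR=R\nu_*\widehat{\cO}^+_Y,\qquad \tO=L\eta_\varpi\cR.$$

\begin{pr}\label{pbms}
1. The sheaf $\cH^b(\tO)$ is canonically isomorphic to the Breuil--Kisin twist
$\Omega^b_{\fY/\cO,\log}\{-b\}$. In particular it is locally free, and it
vanishes unless $0\le b\le d$.

2. The kernel and cokernel of $H^i(Y,\Z_p)\otimes\cO\to H^i(\fY,\cR)$ are killed
by $\fm$.

3. There is a canonical morphism $u:\tO\to\cR$. The cohomology sheaves of its
cone $Q$ lie in degrees $\ge1$ and are killed by $\varpi^d$.
\end{pr}
\begin{proof}
1. This is \cite[Theorem 8.3]{BMS} in the smooth case and
\cite[Theorem 4.11]{CK} in the semistable case.

2. This is the primitive comparison theorem \cite[Theorem 5.1]{Scz}, after
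passage to the limit; cf. \cite[\S5]{BMS}.

3. By \cite[Lemmas 6.4 and 6.10]{BMS} we have
$\cH^b(\tO)\cong\cH^b(\cR)/\cH^b(\cR)[\varpi]$, and there is a morphism $u$ that
induces multiplication by $\varpi^b$ on $\cH^b$. This map is injective, since its
source is torsion-free by part 1. Hence $\cH^b(Q)=\cH^b(\cR)/\varpi^b$. For $b>d$
the sheaf $\cH^b(\cR)$ is killed by $\varpi$, again by part 1.
\end{proof}

\subsection{The basic estimate}\label{sest}

We keep the notation of \S\ref{sbms}. Let $\theta$ be the projection of
$H^i(Y,\Z_p)\otimes\C_p$ onto the sum of its Hodge--Tate components of type
$\C_p(-b)$ with $b>i-c$.

\begin{pr}\label{pest}
There is a finitely generated $\cO$-submodule $P$ of the image of $\theta$ with
the following properties.

1. If $\alpha\in H^i(Y,\Z_p)$ has coniveau $\ge c$ modulo $p^k$, then
$\varpi^{3di}\theta(\alpha)\in p^kP$.

2. If $\cY$ is smooth and all $H^a(\cY,\Omega^b)$ are torsion-free, then
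$\varpi P\subset\theta(H^i(Y,\Z_p)\otimes\cO)$.
\end{pr}
\begin{proof}
By Proposition \ref{pbms}(2,3), we may identify $H^i(Y,\Z_p)\otimes\C_p$ with
$H^i(\fY,\tO)[1/p]$ by means of $u$. Consider the spectral sequence
\begin{equation}\label{ess}
E_2^{ab}=H^a(\fY,\cH^b(\tO))\Longrightarrow H^{a+b}(\fY,\tO).
\end{equation}
Its terms are finitely presented $\cO$-modules. After inverting $p$ they become
$H^a(\cY_K,\Omega^b)\otimes_K\C_p(-b)$, and the sequence degenerates for reasons
of dimension.

Put $T=\tau_{>i-c}\tO$. The $E_2$-page of the analogous spectral sequence for $T$
is a quotient of that of (\ref{ess}). So that sequence also degenerates after
inverting $p$, and the map $H^i(\fY,\tO)[1/p]\to H^i(\fY,T)[1/p]$ is identified
with $\theta$. We define $P$ to be the image of $H^i(\fY,T)$ in
$H^i(\fY,T)[1/p]$. It is finitely generated because $\cO$ is coherent.

1. Let $Z\subset Y$ be a closed subset of codimension $\ge c$ outside which
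$\alpha$ vanishes modulo $p^k$. Let $Z_0$ be the special fibre of its closure in
$\cY\otimes\cO$. This closure is flat over the valuation ring $\cO$, so
$\dim Z_0\le d-c$. Put $\fU=\fY\setminus Z_0$. The adic generic fibre of $\fU$
does not meet $Z$. Hence $\alpha$ maps to zero in $H^i(\fU,\cR/p^k)$; here and
below, reduction modulo $p^k$ is derived.

By Proposition \ref{pbms}(3), the group $H^j(-,Q)$ is killed by $\varpi^{dj}$ on
any open subset of $\fY$. So there is $\beta\in H^i(\fY,\tO)$ with
$u(\beta)=\varpi^{di}\alpha$. For the same reason $H^{i-1}(\fU,Q/p^k)$ is killed
by $\varpi^{2di}$. Hence $\varpi^{2di}\beta$ maps to zero in $H^i(\fU,\tO/p^k)$,
and therefore in $H^i(\fU,T/p^k)$.

We claim that the restriction $H^i(\fY,T/p^k)\to H^i(\fU,T/p^k)$ is injective.
Choose a finite extension $K'/K$ such that $Z_0$ is defined over its residue
field. The scheme $\cY\otimes O_{K'}/p^k$ is Cohen--Macaulay of pure dimension
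$d$. So the local cohomology sheaves of its structure sheaf along $Z_0$ vanish in
degrees $<c$. By flat base change the same holds on $\cY\otimes\cO/p^k$, and then
for every locally free sheaf on that scheme. The cohomology sheaves of $T/p^k$ are
the locally free sheaves $\cH^b(\tO)/p^k$ with $b>i-c$. For these $b$ we have
$i-b<c$, so
$$H^{i-b}_{Z_0}(\fY,\cH^b(\tO)/p^k)=0.$$
Thus $H^i_{Z_0}(\fY,T/p^k)=0$, which proves the claim.

It follows that the image of $\varpi^{2di}\beta$ in $H^i(\fY,T)$ is divisible by
$p^k$. Its image in $P$ is $\varpi^{3di}\theta(\alpha)$.

2. Here the terms of (\ref{ess}) are torsion-free, so the sequence degenerates
integrally. Hence $H^i(\fY,\tO)\to H^i(\fY,T)$ is surjective. For
$\beta\in H^i(\fY,\tO)$, the class $\varpi u(\beta)$ comes from
$H^i(Y,\Z_p)\otimes\cO$ by Proposition \ref{pbms}(2).
\end{proof}

We now return to the complex variety $X$.

\begin{coro}\label{cest}
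Let $\iota$ be a $p$-adic identification, and fix a norm on $H\otimes\C_p$.

1. There is a constant $C_\iota$ such that
$|\theta_\iota(\alpha)|\le C_\iota p^{-k}$ for all $k\ge1$ and all
$\alpha\in H^i(X,\Z_p)$ of coniveau $\ge c$ modulo $p^k$.

2. If $\iota$ is good and $p>3di+2$, then
$\theta_\iota(\alpha)\in p^{k-1}\fm\Lambda_\iota$ for all such $k$ and $\alpha$.
\end{coro}
\begin{proof}
1. Through $\iota$ we obtain a model $X_K$ over a finite extension $K$ of $\Q_p$.
After enlarging $K$, there is an alteration $f:\cY_K\to X_K$ with $\cY$
projective and strictly semistable \cite[Theorem 6.5]{dJ}. By Proposition
\ref{pfacts}(1), the class $f^*\alpha$ has coniveau $\ge c$ modulo $p^k$. The map
$f^*$ is injective on $H\otimes\C_p$ and respects the Hodge--Tate decompositions.
So the assertion follows from Proposition \ref{pest}(1).

2. Apply both parts of Proposition \ref{pest} to the smooth model obtained from
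$R\to O_K$. This gives
$\theta_\iota(\alpha)\in p^k\varpi^{-3di-1}\Lambda_\iota$. Finally,
$p\varpi^{-3di-1}\in\fm$ because $p-1>3di+1$.
\end{proof}

\section{Galois orbits and the comparison of coniveau filtrations}\label{smain}

A single projection $\theta_\iota$ has a large kernel. In \S\ref{slarge} we show
that, under suitable hypotheses, all these projections together detect every
Galois orbit, and do so integrally for almost all $p$. In \S\ref{sthm} we deduce
the main theorem and its consequences for cycles.

\subsection{Summands with large Galois action; direct summand results}
\label{slarge}

Let $e$ be a motivated projector on $H_\Q$. We put $M=e(H_\Q)$, $M_\Z=e(H)$, and
$M_p=M_\Z\otimes\Z_p$.

\begin{defi}\label{dlarge}
We say that $M$ has {\it large Galois action} if, for some choice of $F$, the
projector $e$ commutes with $\Gamma$ and the following holds. There is a
semisimple subalgebra $\cE\subset\End_\Q(M)$, consisting of motivated
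endomorphisms, whose commutant $\cA$ satisfies two conditions.

(a) For every $p$, the $\Q_p$-span of the image of $\Gamma$ in
$\End(M\otimes\Q_p)$ is $\cA\otimes\Q_p$.

(b) For almost all $p$, its $\Z_p$-span is
$\cA_p=(\cA\cap\End(M_\Z))\otimes\Z_p$.
\end{defi}

This is a form of the Tate and semisimplicity conjectures for endomorphisms of
$M$. With $\cE=\Q$ it says that $M\otimes\Q_p$ is absolutely irreducible for all
$p$, and that $M_\Z/p$ is absolutely irreducible for almost all $p$.

\begin{pr}\label{pdetect}
Assume that $M$ has large Galois action and contains no non-zero Hodge
substructure of Hodge coniveau $\ge c$.

1. Let $S\subset M\otimes\Q_p$ be an irreducible subrepresentation of $\Gamma$.
Then $\theta_\iota(S)\ne0$ for some $p$-adic identification $\iota$. If $p$ is
large enough, then $\iota$ can be chosen to be good.

2. For every $p$ there are finitely many pairs $(\iota_j,g_j)$, with
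$g_j\in\Gamma$, such that the map $x\mapsto(\theta_{\iota_j}(g_jx))_j$ is
injective on $M\otimes\Q_p$.

3. Let $p$ be large enough and $x\in M_p\setminus pM_p$. Then there are a good
$\iota$ and an element $g\in\Gamma$ such that
$\theta_\iota(gx)\notin\fm\Lambda_\iota$.
\end{pr}
\begin{proof}
1. The algebras $\cE$ and $\cA$ have the same centre, which is a product of number
fields. For each factor $E$, the corresponding summand $M_E$ of $M$ is a non-zero
Hodge substructure. By hypothesis, $M_E^{b,i-b}\ne0$ for some $b>i-c$. Fix such a
$b$, and an embedding $\sigma:E\to\C$ whose eigenspace in $M_E^{b,i-b}$ is
non-zero. These finitely many choices do not depend on $p$.

The simple factors of $\cA\otimes\Q_p$ are indexed by the pairs $(E,\fp)$ with
$\fp\mid p$. By Definition \ref{dlarge}(a), the spaces $M_E\otimes_EE_\fp$ are
the isotypic components of the representation $M\otimes\Q_p$. So one of them is a
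sum of copies of $S$.

For this pair $(E,\fp)$, choose $\iota$ as in Lemma \ref{lplaces}. By Proposition
\ref{pfacts}(3), the $\iota\sigma$-eigenspace of $E$ in
$H^b_\iota\cap(M_E\otimes\C_p)$ is non-zero. Since $\iota\sigma$ induces $\fp$,
this eigenspace lies in $(M_E\otimes_EE_\fp)\otimes_{\Q_p}\C_p$. Hence $\C_p(-b)$
occurs in $S\otimes\C_p$, and $\theta_\iota(S)\ne0$.

2. The common kernel of all the maps $x\mapsto\theta_\iota(gx)$ is a
subrepresentation of $M\otimes\Q_p$. It is zero by part 1. Since $M$ is
finite-dimensional, finitely many of these maps suffice.

3. For large $p$ the following conditions hold: $e$ preserves $H\otimes\Z_p$;
condition (b) of Definition \ref{dlarge} is satisfied; and $\cA_p$ is a product
of matrix algebras over rings of integers $O_\fp$ of unramified extensions of
$\Q_p$.

Let $S_\fp$ be the standard module of the factor indexed by $\fp$. By Morita
equivalence,
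$$M_p=\bigoplus_\fp S_\fp\otimes_{O_\fp}W_\fp,\qquad
\cA_px=\bigoplus_\fp S_\fp\otimes_{O_\fp}W'_\fp$$
for free $O_\fp$-modules $W'_\fp\subset W_\fp$. Since $x\notin pM_p$, some
$W'_\fp$ contains a vector $w\notin pW_\fp$. As $p$ is a uniformizer of $O_\fp$,
the module $S_0=S_\fp\otimes w$ is a direct summand of the $\cA_p$-module $M_p$.
It is contained in $\cA_px$.

Let $\pi$ be a $\Gamma$-equivariant projector of $H\otimes\Z_p$ onto $S_0$. Choose
a good $\iota$ for $S=S_0[1/p]$ as in part 1. The projector $\pi$ commutes with
$\theta_\iota$, so
$$\theta_\iota(S_0\otimes\cO)=\pi\Lambda_\iota$$
is a non-zero direct summand of the finite free module $\Lambda_\iota$. Such a
summand is not contained in $\fm\Lambda_\iota$. Finally, $S_0$ lies in the
$\Z_p$-span of the orbit $\Gamma x$ by condition (b). So some $\theta_\iota(gx)$
lies outside $\fm\Lambda_\iota$.
\end{proof}

\subsection{The main theorem and its consequences}\label{sthm}

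\begin{theo}\label{tmain}
Let $e$ be a motivated projector on $H_\Q$. Assume that its image $M$ has large
Galois action and contains no non-zero Hodge substructure of Hodge coniveau
$\ge c$. Then there is an integer $m\ge1$ with the following property: for every
$n\ge1$ and every $\alpha\in H^i(X,\Z)$ of coniveau $\ge c$ modulo $n$,
$$m\,e(\alpha)\in nM_\Z.$$
\end{theo}
\begin{proof}
It suffices to find integers $m_p\ge0$, almost all zero, such that
$p^{m_p}e(\alpha)\in p^kM_p$ whenever $\alpha$ has coniveau $\ge c$ modulo $p^k$.
Then $m=\prod_p p^{m_p}$ works.

Let $\alpha$ be such a class. By Proposition \ref{pfacts}(1), so is $g\alpha$ for
every $g\in\Gamma$. Moreover,
\begin{equation}\label{ecomm}
\theta_\iota(g\,e(\alpha))=e(\theta_\iota(g\alpha)).
\end{equation}

First let $p$ be arbitrary. By Proposition \ref{pdetect}(2), the formula
$\|x\|=\max_j|\theta_{\iota_j}(g_jx)|$ defines a norm on $M\otimes\Q_p$. By
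(\ref{ecomm}) and Corollary \ref{cest}(1), we have $\|e(\alpha)\|\le Cp^{-k}$,
with $C$ independent of $\alpha$ and $k$. All norms on a finite-dimensional
$\Q_p$-vector space are equivalent, so $m_p$ exists.

Now take $p>3di+2$ so large that $e$ preserves $H\otimes\Z_p$ and Proposition
\ref{pdetect}(3) applies. Suppose that $e(\alpha)=p^jx$ with $j<k$ and
$x\in M_p\setminus pM_p$. The projector $e$ preserves $\Lambda_\iota$. So
(\ref{ecomm}) and Corollary \ref{cest}(2) give
$$\theta_\iota(gx)\in p^{k-1-j}\fm\Lambda_\iota\subset\fm\Lambda_\iota$$
for all good $\iota$ and all $g\in\Gamma$. This contradicts Proposition
\ref{pdetect}(3). Hence we can take $m_p=0$.
\end{proof}

\begin{coro}\label{cmain}
Assume $\GHC(X,i,c)$, and assume that a motivated complement $M$ of
$N^cH^i(X,\Q)$ has large Galois action.

1. The cokernel of the reduction map $N^cH^i(X,\Z)\to N^cH^i(X,\Z/n)$ is killed by
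a positive integer independent of $n$. In particular, the map is surjective for
all $n$ prime to this integer.

2. If $(i,c)=(2r-1,r-1)$, then $\AJ_{tr}(\Griff^r(X)_{tors})$ is finite.

3. If $(i,c)=(3,1)$, then $\Griff^2(X)_{tors}$ is finite.
\end{coro}
\begin{proof}
Let $e$ be the projector onto $M$ with kernel $N^cH^i(X,\Q)$. By $\GHC(X,i,c)$,
the space $M$ contains no non-zero Hodge substructure of Hodge coniveau $\ge c$.
So Theorem \ref{tmain} provides an integer $m$.

1. Let $t$ be the exponent of $H^{i+1}(X,\Z)_{tors}$. Let $t'$ be the index of
$N^cH^i(X,\Z)$ in the kernel of $e:H^i(X,\Z)\to M$; it is finite.

If $\xi\in N^cH^i(X,\Z/n)$, then $t\xi$ lifts to an integral class $\alpha$. By
the theorem, $m\alpha=n\alpha'+\alpha''$ for integral classes $\alpha',\alpha''$
with $e(\alpha'')=0$. Thus $tt'm\xi$ is the reduction of
$t'\alpha''\in N^cH^i(X,\Z)$.

2. The map $e$ identifies the target of (\ref{eaj}) with $M/M_\Z$. By Proposition
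\ref{ptors}(1) and the theorem, the image of (\ref{eaj}) lies in the finite group
$m^{-1}M_\Z/M_\Z$.

3. Combine part 2 with Proposition \ref{ptors}(2).
\end{proof}

\section{On abelian varieties and other examples}\label{sappl}

In \S\ref{smt} we derive the condition of Definition \ref{dlarge} from the
Mumford--Tate conjecture. In \S\ref{sthree} we check the generalized Hodge
conjecture for abelian threefolds. The unconditional results are in
\S\ref{suncond}.

\subsection{The relation to the Mumford--Tate conjecture}\label{smt}

Let $G$ be the Mumford--Tate group of $H_\Q$, and put
$G(\Z_p)=G(\Q_p)\cap\operatorname{GL}(H\otimes\Z_p)$. The {\it integral
Mumford--Tate conjecture} for $H^i(X)$ says that, for a suitable $F$, the image of
$\Gamma$ in $\operatorname{GL}(H\otimes\Z_p)$ is a subgroup of $G(\Z_p)$ of index
bounded independently of $p$. For $H^1$ of an abelian variety it follows from the
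usual Mumford--Tate conjecture, by Cadoret and Moonen \cite[Theorem A]{CM}.

\begin{pr}\label{pmt}
A motivated summand $M$ of $H_\Q$ has large Galois action in each of the following
cases.

1. All Hodge endomorphisms of $M$ are motivated, and the integral Mumford--Tate
conjecture holds for $H^i(X)$.

2. There is a motivated isomorphism of $M$ with a summand of $H^i(A,\Q)$, where
$A$ is an abelian variety satisfying the Mumford--Tate conjecture.
\end{pr}
\begin{proof}
1. Let $\cE$ be the algebra of all Hodge endomorphisms of $M$. The group $G$ is
connected and reductive, and $G(\Q)$ is Zariski dense in it. So the commutant
$\cA$ of $\cE$ is the span of the image of $G(\Q)$.

Choose $N\ge1$ such that, for every $p$, the image of $\Gamma$ contains all $N$-th
powers of elements of $G(\Z_p)$. The $N$-th power map of $G$ is dominant. Hence
there are $g_1,\dots,g_s\in G(\Q)$ such that the images of $g_1^N,\dots,g_s^N$
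form a basis of $\cA$. For almost all $p$, the $g_j$ belong to $G(\Z_p)$ and this
basis is a $\Z_p$-basis of $\cA_p$. This proves condition (b) of Definition
\ref{dlarge}. Condition (a) holds because an open subgroup of $G(\Q_p)$ is Zariski
dense.

2. Changing the lattice $M_\Z$ affects only finitely many primes, so we may assume
that $X=A$. Hodge endomorphisms of $M$ are then motivated, by Proposition
\ref{pfacts}(2). Repeat the previous argument with $G$ the Mumford--Tate group of
$H^1(A,\Q)$, acting on $M\subset\bigwedge^iH^1(A,\Q)$, and use the theorem of
Cadoret and Moonen.
\end{proof}

\begin{theo}\label{tcond}
1. Let $A$ be an abelian variety satisfying the Mumford--Tate conjecture. Let
$L\subset H^i(A,\Z)$ be the lattice of the largest Hodge substructure of Hodge
coniveau $\ge c$. Then there is $m\ge1$ such that, for all $n$, the group
$m\cdot N^cH^i(A,\Z/n)$ is contained in the image of $L$.

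2. Let $X$ be arbitrary. Assume $\GHC(X,3,1)$, the Hodge conjecture for
$X\times X$, and the integral Mumford--Tate conjecture for $H^3(X)$. Then
$\Griff^2(X)_{tors}$ is finite.
\end{theo}
\begin{proof}
1. Let $e$ be a Hodge projector with kernel $L\otimes\Q$. It is motivated, and
Theorem \ref{tmain} applies to it by Proposition \ref{pmt}(2). Every class in
$H^i(A,\Z/n)$ lifts to an integral class, so the assertion follows.

2. Combine Proposition \ref{pmt}(1) with Corollary \ref{cmain}(3).
\end{proof}

\subsection{On the coniveau of abelian threefolds}\label{sthree}

The next statement follows from known results; we include the deduction.

\begin{lem}\label{lthree}
$\GHC(A,3,1)$ holds for every complex abelian threefold $A$.
\end{lem}
\begin{proof}
We use \cite[Theorem 0.1]{MZ}: the Hodge group of $A$ is the centralizer of
$\End(A)$ in the symplectic group, and the Hodge classes on all powers of $A$ are
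generated by divisor classes. Write $\End^0=\End\otimes\Q$.

Let $W\subset H^3(A,\Q)$ be an irreducible Hodge substructure with $W^{3,0}=0$.
Then $W(1)\cong H^1(B,\Q)$ for a simple abelian variety $B$. We claim that $B$ is
an isogeny factor of $A$ or an elliptic curve.

Granting this, the Hodge conjecture holds for $B\times A$, by \cite{MZ} in the
first case and by \cite{Mar} in the second. So the map
$H^1(B,\Q)(-1)\to H^3(A,\Q)$ is induced by a cycle of dimension two on
$B\times A$. Its image $W$ is supported on the projection of this cycle to $A$,
which proves the lemma.

It remains to prove the claim. Suppose first that $A$ is not simple. Then $A$ is
isogenous to $E\times S$, where $E$ is an elliptic curve and either $\Hom(E,S)=0$
or $S=E^2$. Let $T\subset H^2(S,\Q)$ be the transcendental part. By the K\"unneth
formula, $H^3(A,\Q)$ is the sum of $H^1(E)\otimes T$ and of copies of summands of
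$H^1(A)(-1)$.

If $S=E^2$, then $H^1(E)\otimes T$ is the sum of $H^1(E)(-1)$ and of an
irreducible Hodge structure containing $H^{3,0}$.

If $\Hom(E,S)=0$, then the Hodge group of $A$ is the product of those of $E$ and
$S$. So the algebra of Hodge endomorphisms of $H^1(E)\otimes T$ is
$\End^0(E)\otimes\End_{Hdg}(T)$. The field $\End_{Hdg}(T)$ is one of the
following:
\begin{itemize}
\item $\Q$, if $S$ is simple and not CM;
\item a quartic CM field with no imaginary quadratic subfield, if $S$ is simple
and CM;
\item the compositum of the fields $\End^0$ of the two elliptic factors, if $S$ is
not simple.
\end{itemize}
If $E$ has complex multiplication, none of these fields contains $\End^0(E)$. So
the tensor product is always a field, and $H^1(E)\otimes T$ is irreducible. It
contains $H^{3,0}$. This proves the claim for non-simple $A$.

Now let $A$ be simple. There are four possibilities for $\End^0(A)$.

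(i) $\End^0(A)=\Q$. Then $H^3$ is the sum of $H^1(-1)$ and of the primitive part,
which is irreducible and contains $H^{3,0}$.

(ii) $\End^0(A)$ is a totally real cubic field. Write
$H^1\otimes\C=V_1\oplus V_2\oplus V_3$. Then $H^3$ is the sum of
$H^1(-1)^{\oplus2}$ and of a piece with complexification
$V_1\otimes V_2\otimes V_3$. This piece is irreducible and contains $H^{3,0}$.

(iii) $\End^0(A)$ is an imaginary quadratic field, necessarily acting with
signature $(2,1)$. As a representation of $\operatorname{GL}_3$ we have
$H^1\otimes\C=V\oplus V^\vee$, and
$$H^3\otimes\C=(V\oplus V^\vee)\oplus(\det V\oplus\det V^\vee)\oplus(U\oplus U^\vee),$$
with $U$ irreducible of dimension six. The last summand contains $H^{3,0}$, and
$W\otimes\C$ is self-dual. So $W\cong H^1(-1)$ or $\dim W=2$.

(iv) $\End^0(A)$ is a sextic CM field. Then $H^3=H^1(-1)^{\oplus2}\oplus P$, where
$P\otimes\C$ has an eigenbasis indexed by the eight CM types. The irreducible
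Hodge substructures of $P$ correspond to the Galois orbits of CM types. The Galois
group contains complex conjugation and an element of order three permuting the
three pairs of embeddings. So there is either one orbit, or two orbits of sizes
two and six. The type of $A$ corresponds to $H^{3,0}$, and its orbit cannot have
size two because $A$ is simple. So again $W\cong H^1(-1)$ or $\dim W=2$.
\end{proof}

\subsection{Unconditional finiteness results}\label{suncond}

\begin{theo}\label{tuncond}
I. The group $\Griff^2(X)_{tors}$ is finite if $X$ is rationally dominated by one
of the following varieties.

1. An abelian threefold.

2. An abelian variety of odd dimension with endomorphism ring $\Z$.

3. A CM abelian variety, or a product of curves with CM Jacobians.

4. A threefold defined over $\Q$ with $b_3=2$ and $h^{3,0}=1$, such as a rigid
Calabi--Yau threefold.

In particular, it is finite for all Fermat hypersurfaces.

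II. Let $X$ itself be as in I.2 or I.3. Then $\AJ_{tr}(\Griff^r(X)_{tors})$ is
finite for every $r\ge2$. Moreover, there is $m\ge1$ such that the maps
$N^cH^i(X,\Z)\to N^cH^i(X,\Z/n)$ are surjective for all $i,c$ and all $n$ prime
to $m$.
\end{theo}
\begin{proof}
By Proposition \ref{ptors}(3), we may assume that $X$ is one of the listed
varieties. We verify the hypotheses of Corollary \ref{cmain} for $(i,c)=(3,1)$ in
cases 1 and 4, and for all $(i,c)$ in cases 2 and 3.

1. The Mumford--Tate conjecture is known in dimension at most three. See
\cite{Ser,Chi} for simple abelian varieties and \cite{Com} for products. To pass
from number fields to finitely generated fields, choose a specialization with the
same Galois image. It has the same endomorphism algebra by Faltings' theorem, and
hence the same Hodge group by \cite{MZ}. Now apply Proposition \ref{pmt}(2) and
Lemma \ref{lthree}.

2. By Serre's theorem \cite{Ser} and the same specialization argument, the Galois
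image is open in the group of symplectic similitudes. So this group is the
Mumford--Tate group, and Proposition \ref{pmt}(2) applies. Each non-zero primitive
cohomology group $P^j$ is irreducible and contains $H^{j,0}\ne0$. Hence a Hodge
substructure of $H^i$ of Hodge coniveau $\ge c$ lies in $h^c\cdot H^{i-2c}$, where
$h$ is an ample class. This gives $\GHC(X,i,c)$.

3. For CM abelian varieties the Mumford--Tate conjecture follows from the main
theorem of complex multiplication \cite{Poh}, and the generalized Hodge conjecture
is proved in \cite{OAI}.

Let $X$ be a product of curves, and let $A$ be the product of their Jacobians. The
restriction $H^i(A,\Q)\to H^i(X,\Q)$ is surjective, so it has a motivated section.
Hence Proposition \ref{pmt}(2) applies to $X$. Also, $\GHC(A,i,c)$ implies
$\GHC(X,i,c)$ by Proposition \ref{pfacts}(1).

A Fermat hypersurface is rationally dominated by a power of a Fermat curve
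\cite{SK}, and the Jacobian of that curve is CM.

4. The Hodge structure $H^3(X,\Q)$ is irreducible of type $(3,0)+(0,3)$. So
$N^1H^3(X,\Q)=0$ and $\GHC(X,3,1)$ holds. Take $F=\Q$. The two-dimensional
compatible system $H^3(X,\Q_p)$ comes from a newform of weight four, as a
consequence of Serre's modularity conjecture; see \cite{GY}. It is absolutely
irreducible for every $p$ \cite{Rib77}, and so is its reduction for almost all $p$
\cite{Rib85}. Thus Definition \ref{dlarge} holds with $\cE=\Q$.
\end{proof}

\begin{rema}\label{rlimits}
1. The method gives no information on a Hodge substructure of Hodge coniveau
$\ge c$, since the projections $\theta_\iota$ only see the Hodge--Tate weights
$b>i-c$. This is why the generalized Hodge conjecture is assumed in Corollary
\ref{cmain}. We do not know whether $\Griff^2(X)_{tors}$ is finite for every $X$.

2. For $r\ge3$ we only bound the Abel--Jacobi image of the torsion. The kernel of
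(\ref{eaj}) can be infinite, as the examples of \cite{Schr} show.

3. The integer $m$ of Theorem \ref{tmain} depends on $X$, and we make no claim of
uniformity in families.
\end{rema}

\end{document}
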